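\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand\Mg{\operatorname{M}_g}
\newcommand\Mb{\overline{\operatorname{M}}}
\newcommand\Mod{\operatorname{Mod}}
\newcommand\PU{\operatorname{PU}}
\newcommand\End{\operatorname{End}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\gr{\operatorname{gr}}
\newcommand\cT{\mathcal{T}}
\newcommand\Qb{\overline{\mathbb{Q}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{A Torelli theorem for Verlinde spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Galois conjugates of the Hitchin connection carry variations of Hodge structure. We prove that these Hodge structures determine a very general curve of genus at least six. This holds for every simple, simply connected group, at every level where the square of the quantum dimension of the smallest representation is irrational, with eight possible exceptions. In particular it holds for the strange dual pair $G_2$, $F_4$ at level one. We deduce it from a general rigidity theorem for period maps on $\Mg$ with finite monodromy at the boundary.
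\end{abstract}
\maketitle

\section{Introduction}
Fix a simple, simply connected complex group $G$ and a level $\ell\geq 1$. A smooth projective curve $X$ of genus $g$ has a Verlinde space
$$V(X)=H^0(\mathcal{M}_G(X),\mathcal{L}^{\otimes \ell}).$$
The Hitchin connection identifies the projectivizations of these spaces as $X$ moves in Teichm\"uller space. Strange dualities, such as Mukhopadhyay's duality between $G_2$ and $F_4$ at level one \cite{Muk}, are flat for this connection. All of this structure is therefore topological, and one may ask what a Verlinde space remembers about the complex structure of $X$.

For $H^1(X,\mathbb{Z})$ the same question is answered by the Hodge filtration and Torelli's theorem. Godfard \cite{Go1,Go2} has supplied the Hodge filtration in the non-abelian case. The monodromy of the Hitchin connection is defined over $\Qb$, and each Galois conjugate $V^{\sigma}$ underlies a polarized complex variation of Hodge structure. For $\sigma=1$ the monodromy is unitary and the period map is constant, but for other $\sigma$ it need not be. Godfard's proof uses rigidity and does not describe the period map. In this paper we prove the Torelli theorem.

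Let $\varpi$ be the highest weight of a smallest non-trivial representation of $G$; for $\operatorname{Spin}_n$, $n\geq 7$, we take the vector representation. Let $d$ be its quantum dimension at level $\ell$.

\begin{theorem}\label{main1}
Suppose that $\varpi$ has level at most $\ell$, that $d^2\notin\mathbb{Q}$, and that $(G,\ell)$ is not one of
\begin{equation}\label{list}
\begin{gathered}
(F_4,3),\quad (F_4,4),\quad (E_6,6),\quad (E_7,10),\quad (E_7,12),\\
(E_8,18),\quad (E_8,30),\quad (E_8,32).
\end{gathered}
\end{equation}
Choose $\sigma\in\operatorname{Gal}(\Qb/\mathbb{Q})$ with $\sigma(d^2)\neq d^2$. Let $X$ be a very general curve of genus $g\geq 6$ and let $X'$ be any smooth curve of genus $g$. If there is an isomorphism of polarized Hodge structures $V^{\sigma}(X)\simeq V^{\sigma}(X')$ defined over $\Qb$, then $X\simeq X'$.
\end{theorem}

Here ``very general'' means outside a countable union of locally closed analytic subsets of positive codimension. For $G_2$ and $F_4$ at level one, $d$ is the golden ratio, so the theorem applies to the spaces of \cite{Muk}. For any fixed $G$ it applies at all large levels, since $d^2$ is an algebraic integer which approaches an integer strictly from below. Some hypothesis is needed: for $E_8$ at level one the Verlinde space is a line.

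We deduce Theorem \ref{main1} from a statement which makes no reference to conformal blocks. Let $\cT$ be Teichm\"uller space and $\Mod$ the mapping class group in genus $g$. By a \emph{variation on $\Mg$} we mean a non-degenerate Hermitian space $(V,h)$, a representation $\rho:\Mod\to\PU(V,h)$, and an equivariant horizontal holomorphic map $\Phi:\cT\to D$ to a period domain for $(V,h)$. We consider three conditions.
\begin{enumerate}
\item[(A)] The image of every Dehn twist has finite order.
\item[(B)] The mapping class group of a four-holed sphere with connected complement has unbounded image.
\item[(C)] $\Phi\circ T\neq\Phi$ for every separating Dehn twist $T$.
\end{enumerate}

\begin{theorem}\label{main2}
Let $g\geq 6$, and consider a variation on $\Mg$ satisfying \textup{(A)}, \textup{(B)} and \textup{(C)}.
\begin{enumerate}
\item The map $\Phi$ is an immersion outside an analytic subset of codimension at least two.
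\item Let $\Omega\subset\cT$ be open and connected, $f:\Omega\to\cT$ holomorphic, and $\gamma\in\PU(V,h)$. If $\Phi\circ f=\gamma\circ\Phi$, then $f$ is the restriction of a mapping class.
\item Let $\Lambda\subset\PU(V,h)$ be countable and let $x\in\cT$ be very general. If $\Phi(x')\in\Lambda\cdot\Phi(x)$, then $x'\in\Mod\cdot x$.
\end{enumerate}
\end{theorem}

In particular, if $\rho(\Mod)$ lies in a discrete group $\Lambda$, then $\Mg\to\Lambda\backslash D$ is generically injective. Proposition \ref{modular} gives a simple criterion under which the theorem applies to the conformal blocks of a modular category.

The geometry of non-unitary conformal blocks has been studied from several directions. Deroin and March\'e \cite{DM} showed that the Fibonacci representations, which are those of $G_2$ and $F_4$ at level one, give complex hyperbolic structures on five moduli spaces of dimension at most four. Eyssidieux and Funar \cite{EF} used quantum representations to prove that universal covers of twisted compactifications of moduli spaces are Stein. Geometric constructions of the Hodge structures in genus zero are given in \cite{BFM,Go3}. None of these results recovers a curve of large genus from its periods.

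The passage from (2) to (3) is the principle of Cox, Donagi and Tu \cite{CDT}. The idea of studying the degree of a period map at degenerate points is used by Friedman \cite{Fri}. Our proof of (2) needs no description of the Hodge filtration. Every divisor in $\Mg$ must reach one of two small boundary strata. Along these strata the degrees of the tangent and normal bundles are so small that Griffiths negativity leaves no room for zeros. The period map is then monomial there, and its local symmetries are controlled by finite reflection groups.

\begin{remark}
The bound $g\geq 6$ comes from a choice of graph in Section \ref{test}. We do not know whether Theorem \ref{main1} holds for the pairs \eqref{list}; they are the cases where our way of checking \textup{(B)} and \textup{(C)} does not apply. We prove no Torelli statement for special curves.
\end{remark}

Section \ref{basic} fixes notation and Section \ref{boundary} describes the period map at the boundary. In Section \ref{reductions} we reduce Theorem \ref{main2} to the absence of divisors fixed by symmetries, which is proved in Section \ref{mirrors}. Theorem \ref{main1} is deduced in Section \ref{verlinde}.

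\section{Notations and basic definitions}\label{basic}
Until the end of Section \ref{mirrors} we fix a variation as in Theorem \ref{main2}, and we put $N=3g-3$.

\subsection{Period maps}
The bundle $\End V$ is a polarized variation of weight zero. The Higgs field $\theta=d\Phi$ takes values in the horizontal bundle $\gr^{-1}\End V$, and its values at any one point commute. We give $D$ an invariant Hermitian metric extending the Hodge metric. We use two standard facts. The first follows from semisimplicity and the theorem of the fixed part \cite{Del,And,Sim}.

\begin{fact}\label{closure}
Consider a polarized complex variation on a smooth quasi-projective base, and let $H$ be the identity component of the Zariski closure of its monodromy.
\begin{enumerate}
\item The group $H$ is reductive. The Zariski closure of the period image in the flag variety is an $H$-orbit $\prod_i\check D_i$, where the $\check D_i$ are flag varieties of simple factors $H_i$ of $H$. The projection to any monodromy invariant partial product is again a period map. In particular, a period map with finite monodromy is constant.
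\item The variation is a direct sum of terms $\mathbb{L}\otimes W$, where $W$ is a constant Hodge structure and $\mathbb{L}$ is an irreducible local system. The Hodge decomposition of $\mathbb{L}$ is unique up to shift.
\end{enumerate}
\end{fact}

The second follows from Griffiths' curvature formula \cite{Gri,Zuo}.

\begin{fact}\label{negative}
Consider a variation on a compact orbifold curve. Let $s$ be a non-zero map from a line bundle $A$ to a Hodge bundle of an exterior power of $\End V$, whose image is killed by the Higgs field. Then the line subbundle generated by $s$ has non-positive curvature. Hence $s$ has at most $-\deg A$ zeros, with equality exactly when this subbundle is flat. The inequality is strict for $s=\theta$.
\end{fact}

\subsection{The boundary}
Choose $r$ with $\rho(T)^r=1$ for all Dehn twists $T$. Near a stable curve, $\Mb_g$ has coordinates $(q_k,z)$, where $k$ runs over the nodes and $z$ is a system of coordinates on the stratum. Put $q_k=t_k^r$, and call the resulting polydisc a \emph{chart}. The map $\Phi$ extends holomorphically to each chart, with values in $D$ \cite{Gri}. The twist $T_k$ about the node $k$ multiplies $t_k$ by $e^{2\pi i/r}$. Thus $\End V$ extends to the $r$-th root stack of $\Mb_g$, is algebraic there, and restricts to every stratum.

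Degrees and orders of vanishing are normalized as on $\Mb_g$, so that $t_k$ has order $1/r$. We parametrize strata by products of moduli spaces of pointed curves, so that their nodes are labelled.

A \emph{cusp} is a stratum of dimension zero. It is given by a cubic graph, whose edges are the nodes. An \emph{$F$-curve} is a closed stratum $\Mb_{0,4}$. It corresponds to a four-holed sphere in the surface, and we call it \emph{non-separating} if this sphere has connected complement. All $F$-curves through a $3$-connected cusp are non-separating. A cusp is \emph{good} if its graph is $3$-connected and has no triangles.

\subsection{Two test strata}\label{test}
Contract one edge of the Petersen graph. The result has genus $6$, is $3$-connected, has no triangles, and is trivalent apart from one vertex of valence four. If we subdivide two disjoint edges and join the two new vertices, the genus goes up by one and the other properties persist. So such a graph exists in each genus $g\geq6$. Let $C$ be its $F$-curve. Splitting a vertex of valence four preserves $3$-connectivity and creates no triangle, so all three cusps of $C$ are good.

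Next take a $3$-connected cubic graph of genus $g$ which contains a triangle, and smooth the three nodes of the triangle. This gives a stratum $S=\operatorname{M}_{1,3}$, with a $j$-invariant $j:S\to\mathbb{C}$.

\begin{lemma}\label{divisors}
Let $E\subset\Mg$ be an irreducible divisor with closure $\overline E\subset\Mb_g$. If $\overline E$ does not meet $C$, then it contains a fibre of $j$ and does not contain $S$.
\end{lemma}
\begin{proof}
By \cite{AC}, $E$ is the zero locus of a section $F$ of a power $\lambda^a$ of the Hodge line bundle. The boundary of the normalized Satake compactification of $\Mg$ has codimension two. So $F$ extends to it, and $a>0$. On $\Mb_g$ write $\operatorname{div}F=\overline E+\sum b_i\delta_i$. We have $\lambda\cdot C=0$, $\delta_0\cdot C=3-4=-1$, and $\delta_i\cdot C=0$ for $i>0$. Hence $b_0=0$, and $\operatorname{div}F=\overline E$ on the locus of curves without separating nodes. In particular $F$ does not vanish on $C$.

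All curves of geometric genus zero map to a single point of the Satake compactification, and $F$ is non-zero there. The closure of $S$ maps onto a complete curve through this point, and the fibres of $j$ are contracted. Since $\lambda$ is ample, $F$ has a zero elsewhere on this curve.
\end{proof}

\section{The period map at the boundary}\label{boundary}

\subsection{Orders of vanishing}
Suppose that $\Phi$ is not constant on an $F$-curve. Its logarithmic tangent bundle has degree $-1$, and the Higgs field on this bundle vanishes at the three cusps to positive orders $\varepsilon_1,\varepsilon_2,\varepsilon_3$. Fact \ref{negative} gives
\begin{equation}\label{angles}
\varepsilon_1+\varepsilon_2+\varepsilon_3<1
\end{equation}
and shows that there is no other zero. So $\Phi$ is an immersion on the open $F$-curve. The twist about the node formed at the $i$-th cusp acts on the tangent line of the image curve by $e^{2\pi\sqrt{-1}\,\varepsilon_i}\neq1$.

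\begin{lemma}\label{epsilon}
The map $\Phi$ is non-constant on every non-separating $F$-curve. The orders $\varepsilon_i$ of all these curves are equal to one number $\varepsilon$, and $0<\varepsilon<1/3$.
\end{lemma}
\begin{proof}
Stabilizers of points of $D$ are compact, so (B) gives the first statement. By Fact \ref{closure}(2), applied to $\End V$, the orders depend only on the local system on the $F$-curve. The group $\Mod$ acts transitively on pairs consisting of a four-holed sphere with connected complement and a non-peripheral essential simple closed curve in it. Hence all the orders agree, and \eqref{angles} gives the bound.
\end{proof}

Let $\Sigma$ be a stratum whose closure contains a $3$-connected cusp, and let $k$ be one of its nodes. Restrict $\Phi$ to the larger stratum obtained by smoothing only $k$, and expand along $\overline\Sigma$:
$$\theta(t_k\partial_{t_k})=t_k^{a_k}s_k+O(t_k^{a_k+1}),\qquad s_k\not\equiv0,\qquad \nu_k=a_k/r .$$
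The closure of the larger stratum contains the $F$-curve which smooths $k$ at the cusp. Therefore
\begin{equation}\label{nu}
0<\nu_k\leq\varepsilon<1/3 .
\end{equation}
A change of coordinates alters $t_k\partial_{t_k}$ only by $O(t_k^r)$. So $s_k$ is a well defined map
$$s_k:\mathcal{N}_k^{\,\nu_k}\longrightarrow\gr^{-1}\End V$$
on $\overline\Sigma$, where $\mathcal{N}_k$ is the normal line bundle of the node. It commutes with the Higgs field of $\overline\Sigma$. Thus Fact \ref{negative} applies to $s_k$ on any complete curve in $\overline\Sigma$ on which it is not identically zero.

\subsection{Regular points}
\begin{definition}
A point $x\in\Sigma$ is \emph{regular} if $\Phi|_\Sigma$ is an immersion at $x$ and $s_k(x)\neq0$ for every node $k$.
\end{definition}
Every $3$-connected cusp is regular. A point of $\Mg$ is regular when $\Phi$ is an immersion there.

\begin{lemma}\label{local}
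Let $x$ be a regular point.
\begin{enumerate}
\item On a small chart at $x$, the map $\Phi$ is finite, and it is an immersion away from the boundary. Its image is an irreducible germ $Y_x$.
\item The normalization of $Y_x$ is the quotient of a smooth germ $\widehat Y_x$, with coordinates $(u_k,z)$, by a finite group which acts diagonally on the $u_k$, trivially on $z$, and freely in codimension one. Here $u_k$ is a power of $t_k$, and $T_k$ acts on $\widehat Y_x$ as a complex reflection of order at least four.
\end{enumerate}
\end{lemma}
\begin{proof}
The $T_k$ act on $D$ through a finite abelian group fixing $\Phi(x)$. Choose coordinates on $D$ which are eigenfunctions for this group. Since $s_k(x)\neq0$, the pull back of one of them contains the monomial $t_k^{a_k}$. It then has the same character as this monomial. As $a_k<r$, it equ $t_k^{a_k}$ times an invariant unit. Some other coordinates restrict to coordinates on $\Sigma$, and these are invariant. After an equivariant change of coordinates on the chart, the functions $t_k^{a_k}$ and $z$ are among the components of $\Phi$. This proves (1).

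The local ring of the normalization lies between $\mathbb{C}\{t_k^{a_k},z\}$ and $\mathbb{C}\{t_k,z\}$. So it is the ring of invariants of a subgroup of $\prod\mu_{a_k}$. Let $\widehat Y_x$ be the quotient of the chart by the reflections in this subgroup. Then $t_k^{a_k}$ is a power of $u_k$, and $T_k$ multiplies it by $e^{2\pi i\nu_k}$. By \eqref{nu} this has order at least four.
\end{proof}

We call the hypersurfaces $u_k=0$, and their images in the normalization, the \emph{node divisors}. We identify $\{u=0\}$ with the germ of $\Sigma$.

\begin{lemma}\label{Cregular}
Every point of $C$ is regular.
\end{lemma}
\begin{proof}
The cusps are $3$-connected, and $\Phi|_C$ is an immersion elsewhere. Each $\mathcal{N}_k$ has degree $0$ or $-1$ on $C$. So $s_k$ has at most $\nu_k<1$ zeros, and hence has none away from the cusps.
\end{proof}

We turn to $S$. Let $\Pi$ be the kernel of the map from the mapping class group of the three-holed torus to $\operatorname{SL}_2(\mathbb{Z})$. It is the monodromy group of the fibres of $j$. The Zariski closure of $\rho(\Pi)$ is normal in that of the monodromy of $S$. Using Fact \ref{closure}, write
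$$\Phi|_S=(\Phi',\Phi'')\quad\text{with values in }\check D'\times\check D'',$$
where $\check D'$ is the product of the factors belonging to this normal subgroup. Then the image of each lifted fibre of $j$ is Zariski dense in a slice $\check D'\times\{\mathrm{pt}\}$.

\begin{lemma}\label{Sregular}
A general point $x$ of any fibre of $j$ is regular, and $\Phi'$ is an immersion at $x$.
\end{lemma}
\begin{proof}
Consider the three $F$-curves in $\overline S$ through the cusp used to define $S$. Their monodromy lies in the product of $\rho(\Pi)$ and the finite group generated by one twist. So $\Phi''$ is constant on them, and $\Phi'$ has order $\varepsilon$ along each. The proof of Lemma \ref{local}(1) now shows that $\Phi'$ is generically an immersion.

Let $B\to\Mb_{1,3}$ be a general pencil of plane cubics, marked at three base points. It passes through a general point of $S$ and meets every fibre of $j$. It has $12$ nodal members, and $\lambda\cdot B=\psi_i\cdot B=1$. The logarithmic canonical class $13\lambda+\sum\psi_i-\delta$ therefore has degree $4$ on $B$.

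The Jacobian $\wedge^3d\Phi'$ is killed by the Higgs field, and it vanishes to positive order at the nodal members. By Fact \ref{negative} it has fewer than $4$ other zeros on $B$. But a fibre of $j$ is the zero divisor of a modular form of weight $4$, $6$ or $12$, so it has degree at least $4$ on $B$. Hence the Jacobian does not vanish identically on any fibre.

Finally, each $\mathcal{N}_k$ has degree $0$ or $-1$ on $B$. So $s_k$ has no zero at a smooth member of $B$, and does not vanish identically on any fibre.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}(1)]
By Lemma \ref{local}, the degeneracy locus of $d\Phi$ is a proper algebraic subset of $\Mg$ whose closure contains no regular point. By Lemmas \ref{divisors}, \ref{Cregular} and \ref{Sregular}, it contains no divisor.
\end{proof}

\subsection{Recovering the graph of a cusp}
\begin{lemma}\label{graph}
Let $y,y'$ be good cusps. Suppose that $\gamma\in\PU(V,h)$ carries $Y_y$ to $Y_{y'}$ and node divisors to node divisors. Then the induced bijection of edges preserves adjacency.
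\end{lemma}
\begin{proof}
Let $C_l$ be the $F$-curve through $y$ which smooths the edge $l$. For $k\neq l$, let $L_{lk}$ be the line subbundle generated by $s_k$ on $C_l$. We claim that $k$ and $l$ are non-adjacent if and only if
\begin{equation}\label{split}
L_{lk}\text{ is flat, and its fibre at $y$ is the tangent line of }\Phi(C_k).
\end{equation}

If the edges are non-adjacent, then $\deg\mathcal{N}_k=0$ on $C_l$. By Fact \ref{negative}, $s_k$ has no zeros and $L_{lk}$ is flat. This gives \eqref{split}.

Suppose that they are adjacent and that the fibre at $y$ is the tangent line of $\Phi(C_k)$. Comparing eigenvalues of $T_k$ gives $\nu_k=\varepsilon$. Five edges leave the three vertices of $k\cup l$. The rest of the graph is connected, because each of its components must receive at least three of these edges. Hence at each cusp of $C_l$ the $F$-curve smoothing $k$ is non-separating, and has order exactly $\varepsilon$. So $s_k$ is non-zero at all three cusps. It has no other zeros since $\nu_k<1$. Thus $\deg L_{lk}=-\varepsilon$, and $L_{lk}$ is not flat. By analyticity it is not flat near $y$. This proves the claim.

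Consider the image of the surface which smooths $k$ and $l$. Its limiting tangent plane at a general point of $\Phi(C_l)$ is the sum of the tangent line of that curve and $L_{lk}$. These two lines are orthogonal, since $T_k$ has different eigenvalues on them. So \eqref{split} depends only on $Y_y$, its node divisors and the metric of $D$.
\end{proof}

\section{The proof of Theorem \ref{main2}: Main reductions}\label{reductions}
Let $\check D=\prod\check D_i$ be the Zariski closure of $\Phi(\cT)$, as in Fact \ref{closure}. Each germ $Y_x$ is Zariski dense in $\check D$. A \emph{symmetry from $x$ to $x'$} is an automorphism of $\check D$, induced by an element of $\PU(V,h)$, which carries $Y_x$ to $Y_{x'}$. The germs are defined up to monodromy, and we fix lifts whenever we work locally.

\subsection{Finiteness of symmetries}
\begin{lemma}\label{killing}
No non-zero holomorphic vector field on $\check D$ is tangent to the image of $\Phi$.
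\end{lemma}
\begin{proof}
Such vector fields form a Lie subalgebra $\mathfrak{s}\subset\bigoplus_i\operatorname{Lie}\Aut(\check D_i)$, normalized by $H$. By \cite{Dem}, each summand is simple, and either equals $\operatorname{Lie}H_i$ or is the sum of $\operatorname{Lie}H_i$ and one different non-trivial irreducible module. So if $\mathfrak{s}\neq0$, it contains some $\operatorname{Lie}H_i$.

The projection of $\Phi$ to the product of the factors with $\operatorname{Lie}H_i\not\subset\mathfrak{s}$ is then a period map with positive dimensional general fibres. Its Griffiths line bundle is nef but not big. Every non-zero nef class on $\Mb_g$ is big \cite{GKM}. So this projection is constant and there are no such factors. Hence $\Phi$ has open image in $\check D$. Since $\Phi$ is horizontal, it takes values in a Hermitian symmetric domain $D_0$ of dimension $N$.

At a good cusp, the $N$ eigenfunctions in the proof of Lemma \ref{local} now form a full coordinate system of $D_0$. So the $T_k$ act on $D_0$ as $N$ commuting reflections of order at least four. They are conjugate, and their conjugates generate $\Mod$, so $D_0$ is irreducible. Invariance under the $T_k$ forces the curvature component $R_{a\bar bc\bar e}$ to vanish unless $\{a,c\}=\{b,e\}$. The isotropy group therefore contains a torus of dimension $N$, which among irreducible domains happens only for the ball.

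The ball has strictly negative bisectional curvature. This contradicts the flatness of $L_{lk}$ for non-adjacent edges in \eqref{split}.
\end{proof}

Let $M^\circ\subset\Mg$ be the set of regular curves without automorphisms. Its complement has codimension at least two. Let $Z$ be the set of triples $(x,x',\gamma)$, where $x,x'\in M^\circ$ and $\gamma$ is an isomorphism between the fibres at $x$ and $x'$ of the flat $\check D$-bundle, carrying $Y_x$ to $Y_{x'}$.

\begin{proposition}\label{algebraic}
The set $Z$ is an algebraic variety, and both projections $p_1,p_2:Z\to M^\circ$ have finite fibres. In flat trivializations, $\gamma$ is locally constant on $Z$.
\end{proposition}
\begin{proof}
The connection and the Hodge filtration are algebraic. So for each $n$, the condition that $\gamma$ matches the $n$-jets of $Y_x$ and $Y_{x'}$ is Zariski closed in the bundle of isomorphisms. The intersection of these closed sets is $Z$.

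For a holomorphic arc $(x_s,x'_s,\gamma_s)$ in $Z$, the vector field $\dot\gamma_s\gamma_s^{-1}$ is tangent to $Y_{x'_s}$, and hence to the whole image. By Lemma \ref{killing}, $\gamma_s$ is constant. For fixed $\gamma$, each of $x$ and $x'$ locally determines the other. So the fibres of $p_1$ and $p_2$ are discrete, and therefore finite.
\end{proof}

\begin{corollary}\label{finite}
Any two regular points $x,x'$ have neighborhoods in their charts such that all symmetries from a point of the first to a point of the second lie in one finite subset of $\Aut(\check D)$.
\end{corollary}
\begin{proof}
Such a symmetry is also a symmetry between nearby points of $M^\circ$. The inverse image of $Z$ over a small semialgebraic neighborhood of $(x,x')$ has finitely many connected components. The flat bundle is trivial on the charts, so $\gamma$ is constant on each component.
\end{proof}

\subsection{Reduction to the absence of mirrors}
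\begin{definition}
An irreducible divisor $E\subset\Mg$ is a \emph{mirror} if, at a general point $x\in E$, some symmetry $\tau\neq1$ from $x$ to $x$ fixes the image of the germ of $E$ pointwise.
\end{definition}

\begin{proposition}\label{nomirror}
There are no mirrors.
\end{proposition}

We prove this in Section \ref{mirrors}. Assuming it, we finish the proof of the theorem.

\begin{proof}[Proof of Theorem \ref{main2}(2)]
By part (1), $f$ is generically a local isomorphism. So $(f,\gamma)$ defines an open piece of a component $Z_0$ of $Z$. Let $p_1:Z_1\to\Mg$ be the normalization of $\Mg$ in the function field of $Z_0$. The rational map $p_2:Z_1\dashrightarrow\Mb_g$ is defined in codimension one.

Let $w$ be a general point of a prime divisor $E_1\subset Z_1$. Then $x=p_1(w)$ lies in $M^\circ$. Near $w$, after a branched cover if $p_2(w)$ lies in the boundary, we have $\Phi\circ p_2=\gamma\circ\Phi\circ p_1$ with $\gamma$ constant. The right side has rank $N-1$ on $E_1$, so $p_2(E_1)$ is a divisor. Thus $p_2$ is open at $w$, and $\gamma Y_x$ is the image of the chart at $p_2(w)$.

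Suppose that $p_2(E_1)$ is a boundary divisor, with Dehn twist $T$. Then $\gamma^{-1}\rho(T)\gamma$ preserves $Y_x$ and fixes the image of $p_1(E_1)$ pointwise. It is non-trivial, by Lemma \ref{epsilon} if $T$ is non-separating and by (C) otherwise. So $p_1(E_1)$ is a mirror, which is impossible.

Hence $p_2(w)\in M^\circ$. Near $w$ the correspondence is then the graph of the local isomorphism $\Phi^{-1}\gamma\Phi$, so $p_1$ is unramified at $w$. It follows that $f$ continues along every path in the complement of an analytic subset of $\cT$ of codimension at least two. This complement is simply connected and $\cT$ is Stein, so $f$ extends to a holomorphic map $\cT\to\cT$.

The same applies to a local inverse of $f$, so $f$ is an automorphism of $\cT$. By Royden's theorem \cite{Roy} it is a mapping class.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}(3)]
For each $\gamma\in\Lambda$, consider the analytic set
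$$\{(x,x')\in\cT\times\cT:\ \gamma\Phi(x)=\Phi(x')\}.$$
Write it as a countable union of submanifolds on which the first projection has constant rank. If $x$ is very general, every point $(x,x')$ of this set lies on a piece of rank $N$. It therefore lies on the graph of a local holomorphic map $f$, to which (2) applies.
\end{proof}

\section{Proof of the absence of mirrors}\label{mirrors}

\subsection{Reflections at a regular point}
Let $x$ be regular. By Corollary \ref{finite}, the symmetries from $x$ to $x$ form a finite group. Outside codimension two, $\widehat Y_x$ is the local universal cover of the normalization of $Y_x$. So these symmetries lift, and all their lifts form a finite group $R_x$ acting on $\widehat Y_x$. It contains the reflections $T_k$.

Suppose that the closure of a mirror $E$ passes through $x$. The defining property of $\tau$ persists under analytic continuation along $E$. So, after conjugating by monodromy, we may assume that it holds along a branch of $\overline E$ at $x$. Then $\tau$ fixes $\Phi(x)$. The irreducible germs $Y_x$ and $\tau Y_x$ share open pieces arbitrarily close to $\Phi(x)$, so they are equal. A suitable lift of $\tau$ is thus a reflection in $R_x$. Its fixed hypersurface comes from $E$, and so is not a node divisor.

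\begin{lemma}\label{reflections}
Let $\tau\in R_x$ be a reflection whose fixed hypersurface is not a node divisor. Then one of the following holds.
\begin{enumerate}
\item[(a)] The set $\operatorname{Fix}(\tau)$ contains $\{u=0\}$, and some element of $R_x$ exchanges two node divisors and preserves the others.
\item[(b)] Some $\tau'\in R_x$ preserves every node divisor and acts on $\{u=0\}$ as a reflection, with fixed hypersurface $\operatorname{Fix}(\tau)\cap\{u=0\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Linearize the action and choose an invariant inner product. The roots $e_k$ of the $T_k$ are orthogonal. Let $e$ be the root of $\tau$. If $e$ is orthogonal to all $e_k$, then (b) holds with $\tau'=\tau$.

Otherwise let $P$ be spanned by $e$ and the $e_k$ not orthogonal to it. Then $\dim P\geq2$. The corresponding reflections generate a group which is irreducible on $P$ and trivial on $P^\perp$.

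We claim that $\dim P=2$. By the classification \cite{ST}, a primitive reflection group of rank at least three has no reflection of order at least four. In an imprimitive group, the reflections of order at least four are diagonal, and any one further reflection mixes at most two coordinates. This proves the claim.

The image of our group in $\operatorname{PGL}(P)$ is dihedral, octahedral or icosahedral, and some $T_k$ is a rotation of order at least four in it. In each case an element $\kappa$ exchanges the two eigenlines of $T_k$ in $P$. If $P$ contains a second root $e_l$, we get (a). If not, we get (b) with $\tau'=\kappa T_k\kappa^{-1}$.
\end{proof}

By Lemma \ref{divisors}, Proposition \ref{nomirror} follows once we exclude three cases.

\subsection{Case I: the mirror contains a good cusp}
We show that, at a good cusp, the fixed hypersurface of every reflection is a node divisor. Alternative (b) cannot occur, because the stratum is a point. In case (a), Lemma \ref{graph} gives a transposition of two edges $k,l$ which preserves adjacency. Let $v$ be a vertex of $k$ which is not on $l$. The two other edges at $v$ must both meet $l$. This produces a double edge or a triangle, which a good cusp does not have.

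\subsection{Case II: the mirror contains another point of $C$}
Let $x$ be such a point. By Case I the mirror does not contain $C$, so (b) holds at $x$.

For $z,z'\in C$, write $z\sim z'$ if some symmetry from $z$ to $z'$ carries the divisor of each of the $N-1$ nodes of $C$ to the divisor of the same node. This is an equivalence relation.

The three cusps of $C$ are pairwise inequivalent. Indeed, a symmetry between two of them carries fixed hypersurfaces of reflections to fixed hypersurfaces of reflections. By Case I it then carries all $N$ node divisors to node divisors. By Lemma \ref{graph} it preserves adjacency among the four edges at the vertex of valence four. But the three cusps pair these edges in three different ways.

We next form the quotient by $\sim$. Near a pair $(z,z')$, only finitely many symmetries $\gamma$ occur, by Corollary \ref{finite}. If one of them relates pairs arbitrarily close to $(z,z')$, then it relates $z$ to $z'$, since the germs and their node divisors are irreducible. It then carries the image of the germ of $C$ at $z$ onto the image of the germ at $z'$.

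So $\sim$ is closed, and $O=C/\!\sim$ is a compact Riemann surface. The quotient map $\pi:C\to O$ has the following local form. Let $\Delta_z$ be the disc which normalizes the image of the germ of $C$ in the normalization of $Y_z$. Near $p=\pi(z)$, the surface $O$ is the quotient of $\Delta_z$ by a cyclic group, whose order $n_p$ depends only on $p$.

Let $\alpha_z$ be the order of vanishing on $C$ of a coordinate on $\Delta_z$. Then $\alpha_z=1$ away from the cusps, and $\alpha_z\leq\varepsilon$ at the cusps. The ramification index of $\pi$ at $z$ is $\alpha_zn_{\pi(z)}$. In particular $1/n_{\pi(z)}\leq\alpha_z$.

Since $C$ and $O$ are rational, the Riemann--Hurwitz formula reads
$$\sum_{z\in C}(1-\alpha_z)-2=\deg\pi\cdot\Big(\sum_{p\in O}\big(1-\tfrac1{n_p}\big)-2\Big).$$
The left side equals $1-\sum_{\text{cusps}}\alpha_z$, which is positive. The cusps have three distinct images, so the bracket on the right is at least this same number. Hence $\deg\pi=1$.

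On the other hand, the element $\tau'$ of (b) shows that $n_{\pi(x)}\geq2$. So $\pi$ is ramified at $x$, a contradiction.

\subsection{Case III: the mirror contains a fibre of $j$ but not $S$}
Let $x$ be a general point of this fibre. It is regular by Lemma \ref{Sregular}, and (b) holds there. The symmetry underlying $\tau'$ preserves the image of the germ of $S$, so it preserves its Zariski closure $\check D'\times\check D''$. It fixes the image of the fibre pointwise, so it fixes a slice $\check D'\times\{\mathrm{pt}\}$ pointwise.

An automorphism of a product of flag varieties of simple groups permutes the factors. So our symmetry acts trivially on the component $\check D'$, that is, $\Phi'\circ\tau'=\Phi'$ on the germ of $S$. But $\Phi'$ is an immersion at $x$ by Lemma \ref{Sregular}, and $\tau'$ acts non-trivially on this germ. This contradiction proves Proposition \ref{nomirror}, and with it Theorem \ref{main2}. \qed

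\section{Application to Verlinde spaces}\label{verlinde}
A modular category determines a projective representation of $\Mod$ on its space of conformal blocks $V$ \cite{BK}. Godfard proves that the representations of a modular functor are semisimple \cite{Go2} and that they then underlie polarizable complex variations of Hodge structure \cite{Go1}. We use only the existence of such a variation, and we choose any polarization.

For simple objects $a,b$, let $d_a$ be the categorical dimension, $\vartheta_a$ the twist, and $s_{ab}$ the invariant of the Hopf link. The numbers $s_{ab}/d_b$ are the eigenvalues of the fusion matrix of $a$. One of them is the Frobenius--Perron dimension $\operatorname{FPdim}(a)$, and none has larger absolute value. The following criterion is in the spirit of Masbaum's use of Galois conjugates on the four-holed sphere \cite{Mas}.

\begin{proposition}\label{modular}
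Suppose that a modular category has a simple object $a$ such that $|d_a|<\operatorname{FPdim}(a)$, and such that $\vartheta_e\neq1$ for every simple summand $e\neq\mathbf{1}$ of $a\otimes a^*$. Then its variation on $\Mg$ satisfies \textup{(A)}, \textup{(B)} and \textup{(C)} for all $g\geq6$.
\end{proposition}
\begin{proof}
Condition (A) is Vafa's theorem \cite{BK}.

Choose $b$ with $s_{ab}/d_b=\operatorname{FPdim}(a)$, and let $W$ be the space of blocks on the sphere with labels $a,a^*,b,b^*$. Let $T'$ be the twist around the holes $a,a^*$, and $T''$ the twist around $a,b$. By hypothesis, the vectors fixed by $T'$ form a line, namely the channel with label $\mathbf{1}$. The diagonal coefficient of $T''$ on this line is $s_{ab}/(d_ad_b)$, up to a root of unity, and its absolute value exceeds $1$. If $T'$ and $T''$ preserved a positive definite form, the projection to this line along the other eigenspaces of $T'$ would be orthogonal, and the coefficient would have absolute value at most $1$. So they generate an unbounded group. Both have finite order, so its projective image is unbounded as well.

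Now embed the four-holed sphere in the closed surface, in one of two ways. In the first, the complement is connected. In the second, the holes $a,a^*$ bound one component of the complement, of genus $i-1$, and the holes $b,b^*$ bound another. In both cases the complement has non-zero blocks with the dual labels. By factorization, $W$ is a summand of the restriction of $V$.

The first embedding gives (B). The second shows that $\Phi$ is non-constant on an $F$-curve at one of whose cusps a separating node of genus $i$ is formed. By the discussion of \eqref{angles}, the twist about that node acts non-trivially on the image of $\Phi$. Since $1\leq i\leq g-1$ is arbitrary, this gives (C).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
The Verlinde spaces with the Hitchin connection are the conformal blocks of a modular category \cite{Las,BK,DW}, which is defined over $\Qb$ \cite{ENO}. We apply Proposition \ref{modular} to its conjugate by $\sigma$, with $a=\varpi$.

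We have $\operatorname{FPdim}(\varpi)=d$. The number $\sigma(d)$ is a real eigenvalue of the fusion matrix and $\sigma(d)^2\neq d^2$. Hence $|\sigma(d)|<d$.

The twist of a weight $e$ is $\exp\big(2\pi i\,c_e/(\ell+h^\vee)\big)$. Here $h^\vee$ is the dual Coxeter number, and $c_e$ is the Casimir eigenvalue, normalized to be $h^\vee$ on the adjoint representation. The condition $\vartheta_e\neq1$ is Galois invariant. Every summand of the fusion product $\varpi\otimes\varpi^*$ occurs in the ordinary tensor product, whose non-trivial summands have the following values.
$$
\begin{array}{c|c|c}
G&h^\vee&c_e\\ \hline
\operatorname{SL}_n&n&n\\
\operatorname{Sp}_{2n}&n+1&n,\ n+1\\
\operatorname{Spin}_n&n-2&n-2,\ n\\
G_2&4&2,\ 4,\ 14/3\\
F_4&9&6,\ 9,\ 12,\ 13\\
E_6&12&12,\ 18\\
E_7&18&18,\ 28,\ 30\\
E_8&30&30,\ 48,\ 60,\ 62
\end{array}
$$
For $E_8$ the hypothesis on $\varpi$ forces $\ell\geq2$. So $c_e/(\ell+h^\vee)$ is an integer only for the pairs \eqref{list} and for $\operatorname{Spin}_n$ at level two. In the last case $d=2$, which is excluded.

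Thus Theorem \ref{main2} applies to $V^\sigma$. After marking $X$ and $X'$, an isomorphism as in Theorem \ref{main1} becomes an element of $\PU(V^\sigma,h)$ defined over $\Qb$. There are only countably many such elements, so part (3) of Theorem \ref{main2} gives $X\simeq X'$.
\end{proof}

\end{document}
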